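\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\K{\mathcal K}
\def\A{\mathcal A}
\def\wt{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Triangular Hilbert transforms with convex frequency boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to constants, the norm of the twisted paraproduct whose symbol is the indicator function of an arbitrary planar convex set. In the local $L^2$ range the norm is comparable to $\log(2+n)$, where $n$ counts the dyadic scales occupied by the slopes of the boundary. Half-planes give the triangular Hilbert transform. Convex curves that avoid the coordinate directions give bounded operators with no smoothness assumption, while the disc gives an unbounded operator. We deduce the sharp vector-valued inequality for directional triangular Hilbert transforms. It holds for a full sector of directions and fails for lacunary directions, which is the reverse of the linear theory.
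\end{abstract}

\maketitle

\section{Introduction}

For $\theta\in\R\setminus\{0\}$ and Schwartz functions $f,g$ on $\R^2$, let
\[
H_\theta(f,g)(x,y)=\operatorname{p.v.}\int_\R f(x+\theta t,y)\,g(x,y+t)\,\frac{dt}{t}.
\]
The operator $H_1$ is the \textit{triangular Hilbert transform}, and each $H_\theta$ arises from it by a dilation in $x$. Its boundedness was a long-standing problem, related to Carleson's theorem and to uniform bounds for bilinear Hilbert transforms. Partial results were obtained in \cite{KTZ,Z,DKT}, and averages of $H_\theta$ over $\theta$ were bounded by Durcik and Roos \cite{DR} and, for rough weights, by Lin and Slav\'ikov\'a \cite{LS}. A recent preprint of OpenAI \cite{OAI} proves that $H_1$ maps $L^3\times L^3$ into $L^{3/2}$.

Once a single direction is bounded, averages follow from Minkowski's inequality and no longer show how different directions interact. That interaction is measured by multipliers with a curved boundary. In the linear theory this is the step from the Hilbert transform to Fefferman's disc theorem \cite{Fball}. In the bilinear theory on $\R$ it is the step from the bilinear Hilbert transform to the disc theorem of Grafakos and Li \cite{GL}. Here we take this step for the triangular Hilbert transform.

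Let $\mathcal F^{(1)}$ and $\mathcal F^{(2)}$ be the Fourier transforms in the first and second variable. The \textit{twisted paraproduct} with symbol $m\in L^\infty(\R^2)$ is
\[
T_m(f,g)(x,y)=\frac1{4\pi^2}\int_{\R^2}\mathcal F^{(1)}f(\xi,y)\,\mathcal F^{(2)}g(x,\eta)\,m(\xi,\eta)\,e^{i(x\xi+y\eta)}\,d\xi\, d\eta .
\]
Kova\v c \cite{Kovac} bounded $T_m$ for Calder\'on--Zygmund symbols, and \cite{LS} treats rough homogeneous kernels. The symbol of $H_\theta$ is $i\pi\sgn(\theta\xi+\eta)$. Throughout, $1/p=1/p_1+1/p_2$, and $\|T_m\|$ is the norm from $L^{p_1}(\R^2)\times L^{p_2}(\R^2)$ into $L^p(\R^2)$. The \textit{local $L^2$ range} is $2<p_1,p_2<\infty$, $1<p<2$.

For $\Theta\subset\R\setminus\{0\}$, put
\[
n(\Theta)=\#\{k\in\Z:\ 2^k\le|\theta|<2^{k+1}\text{ for some }\theta\in\Theta\}.
\]
For a convex set $E$, let $\Theta(E)$ be the set of finite nonzero slopes of $\partial E$ at the points where the supporting line is unique.

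\begin{theorem}\label{T:convex}
Let $(p_1,p_2,p)$ lie in the local $L^2$ range. For every convex set $E\subset\R^2$ with nonempty interior,
\[
\|T_{1_E}\|\approx\log\big(2+n(\Theta(E))\big),
\]
with constants depending only on $p_1,p_2$. The lower bound holds whenever $1<p_1,p_2<\infty$ and $p\ge1$.
\end{theorem}

Thus $T_{1_E}$ is bounded exactly when the slopes of $\partial E$ accumulate neither at $0$ nor at $\infty$. A lens whose two arcs have slopes in $[1/2,2]$ gives a bounded operator. The disc and the epigraph of a parabola give unbounded ones. A half-plane gives $H_\theta$ in the whole local $L^2$ range, and hence the averages of \cite{LS} in that range for all integrable odd weights.

The second theorem concerns superpositions in which the functions depend on the direction. Write $\|(f_j)\|_r=\|(\sum_j|f_j|^2)^{1/2}\|_{L^r}$, and let $C(\Theta)$ be the best constant in
\begin{equation}\label{E:vector}
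\Big\|\sum_jH_{\theta_j}(f_j,g_j)\Big\|_{L^p}\le C(\Theta)\,\|(f_j)\|_{p_1}\|(g_j)\|_{p_2}
\end{equation}
over all finite sequences $\theta_j\in\Theta$.

\begin{theorem}\label{T:directions}
Let $\Theta\subset\R\setminus\{0\}$ be nonempty. In the local $L^2$ range,
$C(\Theta)\approx\log(2+n(\Theta))$.
The lower bound holds whenever $1<p_1,p_2<\infty$ and $p\geq1$.
\end{theorem}

In particular, \eqref{E:vector} holds for $\Theta=[1,2]$ and fails for $\Theta=\{2^k:k\in\Z\}$. For linear directional Hilbert transforms on $L^r(\ell^2)$, $r\neq2$, the situation is the opposite: sectors fail \cite{Fball} and lacunary sets are admissible \cite{CF,NSW}.

The obstruction in Theorem~\ref{T:convex} is two-dimensional. Let $B_m$ be the usual bilinear multiplier on $\R$ with symbol $m$. For $B_{1_E}$, discs, lacunary polygons and certain lacunary convex curves were treated in \cite{GL,DG,ST,Ci}, and nondegenerate Lipschitz singularities in \cite{CHL}. General convex sets are the subject of a question raised in \cite{ST,Ci}. As a by-product we obtain the following.

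\begin{corollary}\label{C:line}
In the local $L^2$ range, the operators $B_{1_E}$ with $E\subset\R^2$ convex are uniformly bounded from $L^{p_1}(\R)\times L^{p_2}(\R)$ into $L^p(\R)$.
\end{corollary}

Our upper bounds do not cover $p\ge2$ or the endpoints $p_i=2$. See \cite{Gautam} for obstructions caused by curvature outside the local $L^2$ range.

The first ingredient of the proof is the method of \cite{OAI}. There the form is written as a cyclic trace of three matrices, and this trace is bounded by the dissipation of the energy $\tr\Gamma^{3/2}$ along a Gaussian heat flow. We take from that paper the energy, the order comparison for its Hessian, and the mixed trace inequality, and we include proofs of the versions we need.

For a straight line, the heat flow argument depends on exact integration by parts in three directions. For a curve, the third direction depends on the frequency. The second ingredient deals with this. We attach to the curve a matrix weight, average it over frequency cuts distributed according to the curvature, and parametrize the curve so that the errors in the flow are products of two Littlewood--Paley pieces.

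The third ingredient is the counterexample. It starts from functions concentrated on a strip, as in the known failure of $H_1$ at $p=1$ \cite{KTZ}. We place many such configurations on rectangles of equal area and very different shapes, so that each appears to the others as a function of one variable. This is in the spirit of Fefferman's example for double Fourier series \cite{Fdouble}.

Section~\ref{S:overview} reduces the results to four propositions, which are proved in Sections~\ref{S:heat}--\ref{S:counter}.

\section{Overview of the proof}\label{S:overview}

A small absolute constant $0<\varepsilon<1/10$ will be fixed in Lemma~\ref{L:energy}. A smooth function $\gamma:\R\to\R$ is \textit{admissible} if it is affine near $\pm\infty$, if $\gamma'\ne0$, and if $\log|\gamma'|$ has total variation at most $\varepsilon$. It is \textit{normalized} if also $\gamma'=-1$ near $-\infty$. Any admissible $\gamma$ is normalized by a change of variable $y\mapsto cy$, $c\ne0$. The objects below are defined for normalized curves and carried over to admissible ones by this change of variable.

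Let $Q(X,Y)=5XY-2X^2-2Y^2$. Parametrize the graph of $\gamma$ as $(\alpha(\tau),-\beta(\tau))$, where $\alpha,\beta$ are increasing and
\begin{equation}\label{E:param}
Q(\alpha',\beta')=1 .
\end{equation}
Then $\alpha',\beta'=1+O(\varepsilon)$ are smooth functions of the slope, equal to $1$ near $-\infty$. Put $\kappa=(\alpha,\beta)$. Let $\nu$ be $\varepsilon^{-1}$ times the variation measure of $\log|\gamma'(\alpha(\tau))|$, so that $\nu(\R)\le1$. Set
\[
b_\sigma=1_{(\sigma,\infty)},\qquad b_{-\infty}=1,\qquad \wt\nu=\nu+\delta_{-\infty}.
\]
We use $(\tau,\tau')$ as coordinates in the frequency plane through $(\xi,\eta)=(\alpha(\tau),-\beta(\tau'))$, and write $\Delta\phi=\phi(\tau)-\phi(\tau')$. Then $\sgn(\eta-\gamma(\xi))=\sgn\Delta\tau$. The heat flow produces the symbol
\begin{equation}\label{E:chord}
m_\gamma=\frac{\Delta\alpha\,\Delta\beta\,\Delta\tau}{((\Delta\alpha)^2+(\Delta\beta)^2+(\Delta\tau)^2)^{3/2}}\int b_\rho(\tau)b_\rho(\tau')\,d\wt\nu(\rho),
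\end{equation}
with $m_\gamma=0$ for $\tau=\tau'$. If $\gamma$ is affine, $m_\gamma$ is a constant multiple of $\sgn\Delta\tau$.

A function $u(\tau)$ acts as a Fourier multiplier on $f$ in the variable $\xi=\alpha(\tau)$, and on $g$ in the variable $\eta=-\beta(\tau)$. We denote the results by $uf$ and $ug$. For $z=(x,y)$, $s>0$ and $\ell=\sqrt s$, let
\[
P_sF(z)=\int_{\R^2}\frac{s\,F(x+x',y+y')}{(s+x'^2)(s+y'^2)}\,dx'dy',\qquad
w_\sigma^\pm(\tau)=\big(\pm\ell(\tau-\sigma)\big)_+e^{-\ell|\tau-\sigma|/2}.
\]
Given $f,g,h$, define functions of $(z,s)$ by $a_0^2=P_s|h|^2$, $e_0=0$,
\[
a_1^2=\int P_s|b_\rho f|^2\,d\wt\nu(\rho),\qquad
e_1^2=\sum_\pm\iint P_s|w^\pm_\sigma b_\rho f|^2\,d\wt\nu(\rho)\,d\nu(\sigma),
\]
and define $a_2,e_2$ in the same way from $g$. Finally, put
\[
N_v(z)=\sup_{s>0}a_v(z,s)+\Big(\int_0^\infty e_v(z,s)^2\,\frac{ds}s\Big)^{1/2},\qquad v=0,1,2.
\]

The main estimate is stated on a rectangular torus $\T$ with normalized measure. There $T_m$ multiplies the product of two exponentials by $m(\xi,\eta)$, where $\xi$ is the $x$-frequency of the first and $\eta$ is the $y$-frequency of the second.

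\begin{proposition}\label{P:heat}
For every normalized $\gamma$ and all trigonometric polynomials $f,g,h$ on $\T$,
\[
\Big|\int_\T T_{m_\gamma}(f,g)\,h\Big|\lesssim\int_\T N_0N_1N_2 ,
\]
with an absolute constant.
\end{proposition}

Next we sum over curves with unrelated slopes and replace $m_\gamma$ by the sharp cutoff.

\begin{proposition}\label{P:sum}
Let $\gamma_1,\dots,\gamma_n$ be admissible and $m_j=\sgn(\eta-\gamma_j(\xi))$. In the local $L^2$ range,
\begin{equation}\label{E:sum}
\Big\|\sum_{j=1}^nT_{m_j}(f_j,g_j)\Big\|_{L^p(\R^2)}\lesssim\log(2+n)\,\|(f_j)\|_{p_1}\|(g_j)\|_{p_2}.
\end{equation}
\end{proposition}

The remaining two propositions hold for $1<p_1,p_2<\infty$ and $p\ge1$.

\begin{proposition}\label{P:blowup}
If $E$ is convex with nonempty interior, then $\|T_{1_E}\|\ge1$ and $C(-\Theta(E))\lesssim\|T_{1_E}\|$.
\end{proposition}

\begin{proposition}\label{P:counter}
If $\Theta\ne\emptyset$, then $C(\Theta)\gtrsim\log(2+n(\Theta))$.
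\end{proposition}

\begin{proof}[Proof of Theorems~\ref{T:convex} and~\ref{T:directions}]
The lower bounds follow from Propositions~\ref{P:blowup} and~\ref{P:counter}.

Let $n=n(\Theta(E))<\infty$. Up to a null set, $E$ is the region between a convex and a concave graph over an interval, where either graph may be absent. So it suffices to bound $1_I(\xi)1_{\eta>\gamma(\xi)}$ for a convex or concave $\gamma$ on an interval $I$. Splitting $I$ into three parts, we may assume that $\gamma$ is constant or strictly monotone. The constant case is a product of linear multipliers, and by reflection we may assume that $\gamma$ is increasing.

Split $I$ into consecutive intervals $I_1,\dots,I_N$, $N\lesssim n$, on each of which $\log\gamma'$ varies by at most $\varepsilon$. With $J_j=\gamma(I_j)$, the symbol equals
\[
\sum_j1_{I_j}(\xi)1_{J_j}(\eta)1_{\eta>\gamma(\xi)}+\sum_{j<i}1_{I_j}(\xi)1_{J_i}(\eta)+1_I(\xi)1_{\eta>\sup\gamma}.
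\]
We use Rubio de Francia's inequality \cite{RdF}: for disjoint intervals $L_k$ and $2\le r<\infty$, one has $\|(1_{L_k}(D)F)\|_r\lesssim\|F\|_{L^r}$.

Each $\gamma|_{I_j}$ is a locally uniform limit of admissible functions. Hence Proposition~\ref{P:sum} and this inequality bound the first sum by $O(\log(2+N))$. By repeated bisection of $\{1,\dots,N\}$, the second sum splits into $O(\log(2+N))$ symbols $\sum_k1_{I_k'}(\xi)1_{J_k'}(\eta)$, with disjoint intervals $I'_k$ and disjoint intervals $J_k'$. Each is bounded by the Cauchy--Schwarz inequality and Rubio de Francia's inequality. The last term is a product of linear multipliers. This proves Theorem~\ref{T:convex}.

For the upper bound in Theorem~\ref{T:directions}, apply Proposition~\ref{P:blowup} and Theorem~\ref{T:convex} to $E=\{\eta>\max_j(-\theta_j\xi-\theta_j^2)\}$. The sides of this polygon have exactly the slopes $-\theta_j$.
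\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:line}]
Let $\Phi$ be a bump function. For $f=f_0(x+y)\Phi(y/R)$ and $g=g_0(x+y)\Phi(x/R)$ we have
\[
T_m(f,g)=B_m(f_0,g_0)(x+y)\,\Phi(x/R)\Phi(y/R).
\]
Letting $R\to\infty$ gives $\|B_m\|\lesssim\|T_m\|$.

As above, it suffices to treat $1_I(\xi_1)1_{\xi_2>\gamma(\xi_1)}$ with $\gamma$ convex or concave. Split $I$ into five intervals according to the position of $\gamma'$ relative to $\pm\frac12$ and $\pm2$. If $\frac12\le|\gamma'|\le2$, Theorem~\ref{T:convex} applies to the epigraph or the subgraph.

The trilinear form of $B_m$ lives on $\xi_1+\xi_2+\xi_3=0$, and the local $L^2$ range is invariant under permuting the three functions. If $|\gamma'|\le\frac12$, the condition reads $\xi_3<-\xi_1-\gamma(\xi_1)$. The slopes now lie in $[-\frac32,-\frac12]$, so the first case applies. If $|\gamma'|\ge2$, write the arc as a graph over $\xi_2$. Up to products of linear multipliers, this is the preceding case.
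\end{proof}

\medskip
\textbf{Notation.} Implicit constants depend at most on $p_1,p_2$, and in Section~\ref{S:heat} they are absolute. Inequalities between matrices are in the sense of quadratic forms. We write $\|\cdot\|_{S_1}$ and $\|\cdot\|_{S_2}$ for the trace and Hilbert--Schmidt norms.

\section{Proof of Proposition~\ref{P:heat}: a matrix heat flow}\label{S:heat}

\subsection{Matrix inequalities}
For matrices $W,M\ge0$, put $\Gamma=M^{1/2}WM^{1/2}$ and
\[
\Psi(W,M)=\tfrac23\tr\Gamma^{3/2}=\Psi(M,W).
\]
For an arbitrary matrix $V$, define
\[
D(V;W,M)=\frac1\pi\int_0^\infty\tr(V^*G_tVG_t)\,t^{1/2}dt,\qquad G_t=M(t+WM)^{-1}.
\]
Let $\lambda_i^2$ be the eigenvalues of $\Gamma$, and write $Y=M^{1/2}VM^{1/2}$ in its eigenbasis. Since $G_t=M^{1/2}(t+\Gamma)^{-1}M^{1/2}$,
\begin{equation}\label{E:spectral}
D(V;W,M)=\sum_{i,j}\frac{|Y_{ij}|^2}{\lambda_i+\lambda_j}.
\end{equation}

\begin{lemma}\label{L:matrix}
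\textup{(i)} $D(V;W,M)$ decreases in $W$, increases in $M$, and is homogeneous of degree $-1/2$ in $W$.

\textup{(ii)} $D(AVA^*;AWA^*,M)=D(V;W,A^*MA)$ and $\Psi(AWA^*,M)=\Psi(W,A^*MA)$.

\textup{(iii)} If $B=B^*$, $\|B\|\le\delta$, $BWB\le\delta^2W$ and $BMB\le\delta^2M$, then $D(BV;W,M)\le\delta^2D(V;W,M)$.
\end{lemma}

\begin{proof}
For invertible $M$ we have $G_t=(tM^{-1}+W)^{-1}$, and $G_t$ is continuous in $M\geq0$. This gives the monotonicity in (i), and the homogeneity follows from \eqref{E:spectral}. Part (ii) follows from $A^*M(t+AWA^*M)^{-1}A=A^*MA(t+WA^*MA)^{-1}$ and the cyclicity of nonzero spectra.

For (iii), replace $M$ by $M+cI$ and let $c\downarrow0$ at the end. For $X>0$, the inequalities $BXB\le\delta^2X$ and $BX^{-1}B\le\delta^2X^{-1}$ are equivalent, since both say that $\|X^{1/2}BX^{-1/2}\|\le\delta$. Apply this first to $M$ and then to $G_t^{-1}$ to get $BG_tB\le\delta^2G_t$.
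\end{proof}

Below, $W$ and $M$ always have fixed ranges, one of which is the whole space. By (ii) we may compress both to the smaller range, where they are positive definite. Thus $\Psi$ is smooth. For Hermitian $V$ supported on the range of $W$, the divided difference formula for derivatives of trace functions gives
\[
\Psi_W(V)=\tr(\Gamma^{1/2}Y),\qquad \Psi_{WW}(V,V)=D(V;W,M).
\]
By \eqref{E:spectral} and the Cauchy--Schwarz inequality,
\begin{equation}\label{E:first}
|\Psi_W(V)|^2\le3\Psi\, D(V;W,M),\qquad |\Psi_W(V)|\le(\tr WM)^{1/2}\|Y\|_{S_1}.
\end{equation}
The same statements hold with $W$ and $M$ exchanged.

The next lemma is a form of the mixed trace inequality of \cite{OAI}. Indices $v$ are taken modulo $3$.

\begin{lemma}\label{L:trace}
Let $W_v>0$ and $-W_v\le V_v\le W_v$, and let $A_v$ be matrices of matching sizes. With $M_v=A_vW_{v+1}A_v^*+A_{v-1}^*W_{v-1}A_{v-1}$,
\[
|\tr(V_0A_0V_1A_1V_2A_2)|\lesssim\sum_vD(V_v;W_v,M_v).
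\]
\end{lemma}

\begin{proof}
By Lemma~\ref{L:matrix}(ii) we may assume $W_v=I$. Let $A$ be the block matrix with $A_v$ in position $(v,v+1)$, and let $V=\bigoplus V_v$. The trace in question is $\frac13\tr(AV)^3$.

Write $A=\sum\lambda_iu_iv_i^*$ with $\lambda_1\ge\lambda_2\ge\cdots$ and orthonormal bases $(u_i)$, $(v_i)$. The matrix $r_{ij}=v_i^*Vu_j$ is a contraction, and
\[
\tr(AV)^3=\sum_{i,j,k}\lambda_i\lambda_j\lambda_k\,r_{ij}r_{jk}r_{ki}.
\]
Split the sum into seven parts according to the positions at which the smallest index occurs. After a cyclic shift, each part is a sum in which $j$ and $k$ independently range over either $\{i\}$ or $\{i+1,i+2,\dots\}$. Applying the contraction $(r_{jk})$, we bound it by
\[
\sum_i\lambda_i\Big(\sum_{j\ge i}\lambda_j^2|r_{ij}|^2\Big)^{1/2}\Big(\sum_{k\ge i}\lambda_k^2|r_{ki}|^2\Big)^{1/2}
\lesssim\sum_{i,j}\frac{\lambda_i^2\lambda_j^2}{\lambda_i+\lambda_j}|r_{ij}|^2.
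\]
With $q_t(u)=u/(t+u)$, the last sum equals
\[
\frac1\pi\int_0^\infty\tr\big(q_t(A^*A)Vq_t(AA^*)V\big)\,t^{1/2}dt.
\]
The function $q_t$ is operator monotone, and $A^*A+AA^*=\bigoplus M_v$. The lemma follows.
\end{proof}

\subsection{The weights}
Put $\kappa_0(\tau)=(\tau,0)$, $\kappa_1(\tau)=(0,\tau)$ and $\kappa_2=\kappa$. Let $(F_0,F_1,F_2)=(h,f,g)$. The maps $(\tau,\tau')\mapsto\kappa_{v+1}(\tau')-\kappa_v(\tau)$ are bijections of $\R^2$. Hence there are finite sets $\mathcal S_v\subset\R$ and matrices $A_v$ such that
\[
F_v(z)=\sum_{\tau\in \mathcal S_v,\ \tau'\in \mathcal S_{v+1}}A_v(\tau,\tau')\,e^{iz\cdot(\kappa_{v+1}(\tau')-\kappa_v(\tau))}.
\]
Functions of $\tau$ are identified with diagonal matrices. For matrices indexed by $\mathcal S_2$, define the average over frequency cuts
\[
\K X=\int b_\rho Xb_\rho\,d\wt\nu(\rho).
\]
Since $b_\sigma b_\rho=b_{\max(\sigma,\rho)}$, for $X\ge0$ we have $X\le\K X$ and
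\begin{equation}\label{E:cuts}
\int b_\sigma(\K X)b_\sigma\,d\nu\le3\K X,\qquad\int(1-b_\sigma)(\K X)(1-b_\sigma)\,d\nu\le8\K X .
\end{equation}

Let $W_v^\circ(z,s)$ be the positive definite matrix $\big(e^{iz\cdot\Delta\kappa_v-s(\Delta\tau)^2}\big)_{\tau,\tau'\in \mathcal S_v}$. Set
\begin{gather*}
W_0=W_0^\circ,\qquad W_1=W_1^\circ,\qquad W_2=\K W_2^\circ,\qquad \wt W_v(z,s)=W_v(z,2s),\\
M_v=A_v\wt W_{v+1}A_v^*+A_{v-1}^*\wt W_{v-1}A_{v-1},\qquad\overline M=\K M_2 .
\end{gather*}
We write $\dot X=i[\tau,X]$. Then $\dot W_0=\partial_xW_0$ and $\dot W_1=\partial_yW_1$, while
\[
\partial_xW_2=i[\alpha,W_2],\qquad\partial_yW_2=i[\beta,W_2].
\]
Translating $z$ by a period conjugates each $W_v$ by a diagonal unitary $U_v$, and $U_vA_v=A_vU_{v+1}$. So all scalar quantities below are functions on $\T\times(0,\infty)$.

Let $\mathcal C=\tr(\dot W_0A_0\dot W_1A_1\dot W_2A_2)$. Integration in $z$ selects the terms in which the differences of the two indices at vertices $0$ and $1$ are $-\Delta\alpha$ and $-\Delta\beta$. Integrating also in $s$ and comparing with \eqref{E:chord}, we get
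\begin{equation}\label{E:repr}
\int_0^\infty\!\!\int_\T\mathcal C\,dz\,s^{1/2}ds=-\frac{i\sqrt\pi}2\int_\T T_{m_\gamma}(f,g)\,h .
\end{equation}
Comparing Fourier transforms in $\Delta\tau$ gives $W_v\le\sqrt2\,\wt W_v$ and $\pm\ell\dot W_v\lesssim\wt W_v$. Lemmas~\ref{L:trace} and~\ref{L:matrix}(i) then yield
\begin{equation}\label{E:cubic}
s^{1/2}|\mathcal C|\lesssim\sum_vD(\dot W_v;W_v,M_v).
\end{equation}

To estimate sizes, let $\Pi=\big(e^{iz\cdot\Delta\kappa-\ell|\Delta\tau|}\big)_{\tau,\tau'\in \mathcal S_2}$. A Gaussian density is dominated by a Cauchy density, so $W_2,\wt W_2\lesssim\K\Pi$. The kernel $e^{-\ell|\Delta\tau|}$ is the reproducing kernel of the Sobolev norm
\[
\|\varphi\|_\ell^2=\frac1{2\ell}\int_\R\big(\ell^2|\varphi|^2+|\varphi'|^2\big).
\]
Its quadratic form at a vector $c$ is therefore $\sup\{|\sum c_\tau\varphi(\tau)|^2:\|\varphi\|_\ell\le1\}$. Consequently, for $\phi,\psi\in\{\tau,\alpha,\beta\}$ and $t\in\R$, we have the matrix inequalities
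\begin{equation}\label{E:sobolev}
\big(\varphi(\tau)\overline{\varphi(\tau')}\big)\le\|\varphi\|_\ell^2\big(e^{-\ell|\Delta\tau|}\big),\qquad
\big(e^{it\Delta\phi-\ell|\Delta\tau|}\big)\lesssim\Big(1+\frac{|t|}\ell\Big)^2\big(e^{-\ell|\Delta\psi|}\big).
\end{equation}
For real $u$, put $\A(u)^2=\tr\big(\overline M\,\K(u\Pi u)\big)$. Let $a=a_0+a_1+a_2$ and $e=e_1+e_2$.

\begin{lemma}\label{L:size}
We have $\tr(\wt W_vM_v)+\A(1)^2\lesssim a^2$ and $\int\A(w_\sigma^\pm)^2d\nu(\sigma)\lesssim e^2$. If a matrix $X$ has entries $e^{iz\cdot\Delta\kappa}(u_1\varphi_1)(\tau)(u_2\varphi_2)(\tau')$ with $u_1,u_2$ real, then
\begin{equation}\label{E:rankone}
\|\overline M^{1/2}(\K X)\overline M^{1/2}\|_{S_1}\le\|\varphi_1\|_\ell\|\varphi_2\|_\ell\,\A(u_1)\A(u_2).
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be the centered Gaussian density of variance $4s$. Then
\[
\tr(A_1^*\wt W_1A_1\,u\Pi u)=\int G(t)\sum_{\tau,\tau'}c_\tau(t)\overline{c_{\tau'}(t)}\,e^{-it\Delta\beta-\ell|\Delta\tau|}\,dt,
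\]
where $c_\tau(t)$ is determined by $\sum_\tau c_\tau(t)e^{it'\alpha(\tau)}=(uf)(x+t',y+t)$. Apply \eqref{E:sobolev} with $\psi=\alpha$. The inner sum is then at most $C(1+|t|/\ell)^2$ times the Poisson average of $|uf|^2(\cdot,y+t)$ at $x$ with height $\ell$. Hence the trace is $O(P_s|uf|^2)$.

The term involving $g$ is symmetric, and $\tr(\wt W_0A_0\wt W_1A_0^*)$ is a Gaussian average of $|h|^2$. Replacing $u$ by $b_\rho u$ and integrating in $\rho$ proves the first two assertions.

For the last one, $X=x_1x_2^*$ has rank one and $\K X=\int(b_\rho x_1)(b_\rho x_2)^*d\wt\nu$. By the Cauchy--Schwarz inequality, the left side of \eqref{E:rankone} is at most $\prod_i\tr(\overline M\K(x_ix_i^*))^{1/2}$. Now use the first part of \eqref{E:sobolev}.
\end{proof}

\subsection{Errors caused by curvature}
Call $\phi$ \textit{regular} if
\[
\phi'=c_\phi+\int\omega_\phi(\sigma)\,b_\sigma\,d\nu(\sigma),\qquad c_\phi\in\R,\quad|\omega_\phi|\lesssim\varepsilon .
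\]
This holds whenever $\phi'$ is a fixed smooth function of the slope. In particular, $\tau,\alpha,\beta$ are regular with $c_\phi=1$. The constants in the next lemma do not depend on $\varepsilon$.

\begin{lemma}\label{L:curvature}
Let $W\in\{W_2,\wt W_2\}$.

\textup{(i)} Let $R=\sum_kc_k[\phi_k,[\psi_k,W]]$ have $O(1)$ terms, with $c_k=O(1)$ and $\phi_k,\psi_k$ regular. If $\sum_kc_k\phi_k'\psi_k'=0$, then $\|\overline M^{1/2}R\,\overline M^{1/2}\|_{S_1}\lesssim e^2/s$.

\textup{(ii)} Let $M=\K M'$ with $0\le M'\le\sqrt2M_2$, and let $\phi$ be regular. Then
\[
D\big(i[\phi,W]-c_\phi\dot W;W,M\big)\lesssim\varepsilon^2D(\dot W;W,M)+ae^2/s .
\]
\end{lemma}

\begin{proof}
For $r=1,2$ there is a Schwartz function $\zeta_r$ such that
\begin{equation}\label{E:gauss}
e^{-rs(\Delta\tau)^2}=\int_\R e^{(i\lambda-2)\ell|\Delta\tau|}\,\zeta_r(\lambda)\,d\lambda .
\end{equation}
Indeed, $e^{2u-ru^2}$ is a Schwartz function of $u$. The integrand factorizes at any point lying between $\tau'$ and $\tau$.

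(i) For $\tau>\tau'$ and regular $\phi,\psi$,
\begin{align*}
\Delta\tau\int_{\tau'}^\tau\phi'\psi'-\Delta\phi\,\Delta\psi
&=\iint_{\tau'<t<t'<\tau}(\phi'(t')-\phi'(t))(\psi'(t')-\psi'(t))\,dt\,dt'\\
&=\iint\omega_\phi(\sigma)\omega_\psi(\sigma')\,(\tau-\sigma_2)_+(\sigma_1-\tau')_+\,d\nu(\sigma)\,d\nu(\sigma'),
\end{align*}
where $\sigma_1=\min(\sigma,\sigma')$ and $\sigma_2=\max(\sigma,\sigma')$. The terms $\Delta\tau\int\phi_k'\psi_k'$ cancel in the sum over $k$.

By \eqref{E:gauss}, the part of $R$ with $\tau>\tau'$ is thus an integral of matrices $s^{-1}\K X$ against $O(|\zeta_r(\lambda)|)\,d\lambda\,d\nu\,d\nu$. Here $X$ is as in Lemma~\ref{L:size}, with
\[
u_1=w^+_{\sigma_2},\quad u_2=w^-_{\sigma_1},\quad
\varphi_1=e^{(i\lambda-\frac32)\ell|\tau-\sigma_2|},\quad\varphi_2=e^{(i\lambda-\frac32)\ell|\tau-\sigma_1|}.
\]
Since $\|\varphi_i\|_\ell\lesssim1+|\lambda|$, Lemma~\ref{L:size} bounds this part by $Ce^2/s$. The part with $\tau<\tau'$ is symmetric, and the diagonal vanishes.

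(ii) Let $B=\phi'-c_\phi$. The identity $[b_\sigma(\tau-\sigma),W]=b_\sigma[\tau,W]+[b_\sigma,W](\tau-\sigma)$ gives
\[
[\phi,W]-c_\phi[\tau,W]=B[\tau,W]-\int\omega_\phi\,\big((1-b_\sigma)W(\tau-\sigma)_++b_\sigma W(\sigma-\tau)_+\big)\,d\nu .
\]
By the Cauchy--Schwarz inequality and \eqref{E:cuts}, $BXB\lesssim\varepsilon^2X$ for $X=W$ and $X=M$. So Lemma~\ref{L:matrix}(iii) handles $B[\tau,W]$.

The two terms in the integral are treated alike, and we consider the first. For complex $\omega$ with $|\operatorname{Re}\omega|\le1/2$, put
\[
Y(\omega)=M^{1/2}\int\omega_\phi(\sigma)(1-b_\sigma)W(\tau-\sigma)_+e^{\omega\ell(\tau-\sigma)}\,d\nu(\sigma)\,M^{1/2}.
\]
We work on the range of $M$, where $\Gamma=M^{1/2}WM^{1/2}$ is invertible. By \eqref{E:spectral}, it suffices to prove $\|\Gamma^{-1/4}Y(0)\|_{S_2}^2\lesssim ae^2/s$.

Let $\omega=-\frac12+it$. Then $\Gamma^{-1/2}Y(\omega)=\ell^{-1}\int\omega_\phi X_\sigma X_\sigma'\,d\nu$, where
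\[
X_\sigma=\Gamma^{-1/2}M^{1/2}(1-b_\sigma)W^{1/2},\qquad X'_\sigma=W^{1/2}w_\sigma^+e^{it\ell(\tau-\sigma)}M^{1/2}.
\]
By \eqref{E:cuts}, $\int X_\sigma X_\sigma^*\,d\nu\le8I$. By \eqref{E:sobolev}, $\|X_\sigma'\|_{S_2}\lesssim(1+|t|)\A(w^+_\sigma)$. The Cauchy--Schwarz inequality gives
\[
\|\Gamma^{-1/2}Y(\omega)\|_{S_2}\lesssim(1+|t|)\,e/\ell .
\]
Let $\omega=\frac12+it$. Factorize \eqref{E:gauss} at $\sigma$ and apply \eqref{E:rankone} with
\[
u_1=1-b_\sigma,\quad u_2=w^+_\sigma,\quad\varphi_1=e^{(i\lambda-2)\ell|\tau-\sigma|},\quad\varphi_2=e^{(i\lambda+it-1)\ell|\tau-\sigma|}.
\]
Since $M\lesssim\overline M$ and $\int\A(1-b_\sigma)^2d\nu\le8\A(1)^2$, we obtain
\[
\|Y(\omega)\|_{S_2}\le\|Y(\omega)\|_{S_1}\lesssim(1+|t|)\,ae/\ell .
\]
The three lines theorem, applied to $e^{\omega^2}\Gamma^{\omega/2-1/4}Y(\omega)$, finishes the proof.
\end{proof}

\subsection{The energy estimate}

\begin{lemma}\label{L:energy}
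Let $\varepsilon$ be small enough. Let $0\le\chi\le1$ be Lipschitz and compactly supported in $\T\times(0,\infty)$, with $a\lesssim1$ on its support. Then
\[
\iint\chi^2\sum_vD(\dot W_v;W_v,M_v)\,dz\,ds\lesssim\mathcal E:=\iint\Big(|\partial_s\chi|+|\nabla_z\chi|^2+\chi^2\frac{e^2}s\Big)\,dz\,ds .
\]
\end{lemma}

\begin{proof}
Call $X\ge0$ \textit{controlled} if $\iint\chi^2X\lesssim\mathcal E$. Thus $e^2/s$ is controlled. Suppose that $X\geq0$ is continuous, that $Y$ is controlled, and that on the support of $\chi$
\begin{equation}\label{E:absorb}
X\le-\partial_s\Psi+\dv J+Y,\qquad|\Psi|\lesssim1,\qquad|J|^2\lesssim X+Y .
\end{equation}
Then $X$ is controlled: multiply by $\chi^2$, integrate by parts, and absorb the term $\chi|\nabla\chi||J|$.

We apply this to $\Psi=\Psi(W,M)$ for several pairs $(W,M)$. In each case $\tr WM\lesssim1$ by Lemma~\ref{L:size}, so $\Psi\lesssim1$. The bound on $J$ will always follow from \eqref{E:first}. We abbreviate $D=D(\cdot\,;W,M)$ and $D'=D(\cdot\,;M,W)$, and use the same letters for the associated real bilinear forms.

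\textit{Step 1: an identity.} Suppose that $M$ is independent of $x$ and that
\[
\partial_sM=r\partial_y^2M,\qquad\partial_sW+r\partial_y^2W=\partial_xZ+R .
\]
In $\partial_y\big(\Psi_M(\partial_yM)-\Psi_W(\partial_yW)\big)$ the mixed second derivatives of $\Psi$ cancel. Also $\partial_x\Psi_W(Z)=\Psi_W(\partial_xZ)+D(\partial_xW,Z)$. Therefore
\begin{equation}\label{E:identity}
\partial_s\Psi=\dv J-rD'(\partial_yM)+rD(\partial_yW)-D(\partial_xW,Z)+\Psi_W(R),
\end{equation}
where $J=\big(\Psi_W(Z),\ r\Psi_M(\partial_yM)-r\Psi_W(\partial_yW)\big)$.

\textit{Step 2: the function $f$ alone.} Let $(r,r')$ be $(1,2)$ or $(2,1)$, and take
\[
W=W_2(z,r's),\qquad M=\K\big(A_1^*W_1(z,rs)A_1\big).
\]
Let $\phi'=(r\beta'^2+r')/\alpha'$, so that $\phi$ is regular with $c_\phi=r+r'$. Step~1 applies with
\[
Z=i[\phi,W],\qquad R=[\alpha,[\phi,W]]-r[\beta,[\beta,W]]-r'[\tau,[\tau,W]] .
\]
By Lemma~\ref{L:curvature}(i) and \eqref{E:first}, $|\Psi_W(R)|\lesssim e^2/s$. By Lemma~\ref{L:curvature}(ii), the matrices $\partial_xW$, $\partial_yW$ and $Z$ are close to $\dot W$, $\dot W$ and $(r+r')\dot W$ in the seminorm $D^{1/2}$. For small $\varepsilon$ this gives
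\[
D(\partial_xW,Z)-rD(\partial_yW)\ge\tfrac12D(\dot W)-Ce^2/s .
\]
So \eqref{E:absorb} holds with $X=rD'(\partial_yM)+\frac12D(\dot W)$. Hence $D'(\partial_yM)$ and $D(\dot W)$ are controlled. By Lemma~\ref{L:curvature}(ii), so are $D(\partial_xW)$, $D(\partial_yW)$ and $D(Z)$. The same holds for $g$, with $x$ and $y$ exchanged.

\textit{Step 3: the vertices $0$ and $1$.} Take $M=W_1$, $r=1$ and
\[
W=M_1=A_1\wt W_2A_1^*+A_0^*\wt W_0A_0 .
\]
Let $Z_2,R_2$ be the matrices of Step~2 for $(r,r')=(1,2)$. Step~1 applies with
\[
Z=A_1Z_2A_1^*+2A_0^*(\partial_x\wt W_0)A_0,\qquad R=A_1R_2A_1^*.
\]
Since $A_1^*W_1A_1\lesssim\overline M$, we again have $|\Psi_W(R)|\lesssim e^2/s$.

First replace $A_1$ by $0$. Then \eqref{E:identity} reads $\partial_s\Psi=\dv J-D'(\partial_yM)-2D(\partial_xW)$. This shows that
\[
D\big(A_0^*(\partial_x\wt W_0)A_0;\ A_0^*\wt W_0A_0,\ W_1\big)
\]
is controlled. For general $A_1$, this quantity dominates $D(A_0^*(\partial_x\wt W_0)A_0)$ by Lemma~\ref{L:matrix}(i). By Lemma~\ref{L:matrix}(i) and (ii),
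\[
D(A_1VA_1^*)\le D\big(V;\wt W_2,\K(A_1^*W_1A_1)\big).
\]
By Step~2, the right side is controlled for $V=\partial_x\wt W_2$, $\partial_y\wt W_2$ and $Z_2$. Thus $D(\partial_xW)$, $D(\partial_yW)$ and $D(Z)$ are controlled. Now \eqref{E:identity} and \eqref{E:absorb} show that $D'(\partial_yM)=D(\dot W_1;W_1,M_1)$ is controlled. The vertex $0$ is symmetric.

\textit{Step 4: the vertex $2$.} Take $W=W_2$ and
\[
M=\overline M=\K(A_1^*\wt W_1A_1)+\K(A_2\wt W_0A_2^*).
\]
The first summand is independent of $x$, and the second is independent of $y$. By Lemma~\ref{L:matrix}(i) and Step~2 with $(r,r')=(2,1)$, both $D'(\partial_xM)$ and $D'(\partial_yM)$ are controlled. Moreover $\partial_x\partial_yM=0$, so that
\[
\partial_sM=-Q(\nabla)M,\qquad\partial_sW=Q(\nabla)W+R,
\]
where $R=5[\alpha,[\beta,W]]-2[\alpha,[\alpha,W]]-2[\beta,[\beta,W]]-[\tau,[\tau,W]]$. By \eqref{E:param}, Lemma~\ref{L:curvature}(i) applies to $R$.

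Let $(Q_{ik})$ be the symmetric matrix of $Q$, and put $J_i=\sum_kQ_{ik}\big(\Psi_W(\partial_kW)-\Psi_M(\partial_kM)\big)$. The mixed second derivatives cancel in $\dv J$, and therefore
\[
\partial_s\Psi=\dv J-\sum_{i,k}Q_{ik}D(\partial_iW,\partial_kW)+\sum_{i,k}Q_{ik}D'(\partial_iM,\partial_kM)+\Psi_W(R).
\]
Since $Q(1,1)=1$, Lemma~\ref{L:curvature}(ii) shows that the first sum is at least $\frac12D(\dot W)-Ce^2/s$ for small $\varepsilon$. By \eqref{E:absorb}, $D(\dot W)$ is controlled. It dominates $D(\dot W_2;W_2,M_2)$, because $M_2\le\overline M$.
\end{proof}

\subsection{Stopping times}
We finish with the usual tent decomposition, as in \cite{CMS}. We may assume that $f,g,h\neq0$. Each $N_v$ is then lower semicontinuous and lies between two positive constants.

Let $d_{v,k}(z)\in[0,\infty]$ be the distance from $z$ to $\{N_v\le2^k\}$. For $\mathbf k=(k_0,k_1,k_2)\in\Z^3$, put
\[
d^-=\max_vd_{v,k_v+1},\qquad d^+=\min_vd_{v,k_v},\qquad\mathcal R_{\mathbf k}=\{(z,s):d^-(z)\le\ell<d^+(z)\}.
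\]
These regions cover $\T\times(0,\infty)$.

Fix a nonempty $\mathcal R_{\mathbf k}$, and divide $F_v$ by $2^{k_v}$. Let $0\le\vartheta\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. For $\delta>0$, set
\[
\chi=\vartheta\Big(\frac{\max(d^-,\delta)}\ell\Big)\,\vartheta\Big(\frac\ell{\min(d^+,1/\delta)}\Big).
\]
This function vanishes unless $z\in\Omega_{\mathbf k}:=\bigcap_v\{N_v>2^{k_v}\}$, where $N_v$ refers to the functions before division. For each $z$, its derivatives are supported in $O(1)$ dyadic ranges of $s$, and there $|\partial_s\chi|+|\nabla\chi|^2\lesssim1/s$.

On the support of $\chi$, the point $z$ lies within distance $2\ell$ of a nearest point $z_v\in\{N_v\le2^{k_v+1}\}$, which does not depend on $s$. The kernel of $P_s$ changes by a bounded factor under such a shift. Hence, for the divided functions, $a\lesssim1$ on the support of $\chi$ and $\int\chi^2e^2\,ds/s\lesssim1$. It follows that $\mathcal E\lesssim|\Omega_{\mathbf k}|$.

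Apply \eqref{E:cubic} and Lemma~\ref{L:energy}, let $\delta\to0$, and undo the division. We obtain
\[
\iint_{\mathcal R_{\mathbf k}}|\mathcal C|\,s^{1/2}\,dz\,ds\lesssim2^{k_0+k_1+k_2}|\Omega_{\mathbf k}|.
\]
The sum of the right side over $\mathbf k$ is at most $8\int_\T N_0N_1N_2$. In view of \eqref{E:repr}, Proposition~\ref{P:heat} is proved. \qed

\section{Proof of Proposition~\ref{P:sum}: summing over slopes}\label{S:sum}

We use three classical facts, valid on $\R^2$ and on tori uniformly in the periods; see \cite{Grafakos,FS}. Here $1<r<\infty$, and multipliers act in one variable.
\begin{enumerate}
\item[(a)] If the symbols $u_j$ have sup norm and total variation at most $1$, then $\|(u_j(D)F_j)\|_r\lesssim\|(F_j)\|_r$. The index may also be continuous.
\item[(b)] If $(L_{j,k})_k$ is the dyadic decomposition of $\R$ about an arbitrary point $\xi_j$, then $\|(1_{L_{j,k}}(D)F_j)_{j,k}\|_r\lesssim\|(F_j)\|_r$.
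\item[(c)] Let $\mathcal M$ be the strong maximal operator, which is bounded on $L^r$. If $\mathcal M_j$ is the maximal operator over axis-parallel rectangles of one fixed shape, then $\int(\mathcal M_jF)^q\varphi\lesssim q'\int|F|^q\mathcal M\varphi$ for $\varphi\ge0$ and $1<q\le2$.
\end{enumerate}

\begin{lemma}\label{L:chord}
Inequality \eqref{E:sum} holds for $m_j=m_{\gamma_j}$.
\end{lemma}

\begin{proof}
It suffices to prove the dual form of the inequality for trigonometric polynomials, uniformly over square tori. Indeed, we may periodize Schwartz functions with compact Fourier support and let the period tend to infinity. The norms converge, and the forms converge as Riemann sums.

Apply Proposition~\ref{P:heat} to each $(f_j,g_j,h)$ in the coordinates that normalize $\gamma_j$. Denote the resulting objects by $N_v^j$ and $P_s^j$. We have $(N_0^j)^2\lesssim\mathcal M|h|^2$, and $p'>2$. By H\"older's inequality and symmetry, it remains to show that
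\begin{equation}\label{E:N}
\Big\|\sum_j(N_1^j)^2\Big\|_{L^r}\lesssim\log(2+n)\,\|(f_j)\|_{p_1}^2,\qquad r=p_1/2>1 .
\end{equation}
By Minkowski's inequality we may fix the parameters $\rho_j,\sigma_j$ in the definition of $N_1^j$. By (a) we may then drop $b_{\rho_j}$.

For the maximal part, let $F_j=|f_j|^2$. Decompose the kernel of $P_s^j$ dyadically in each variable. This bounds $\sup_sP_s^j$ by a summable combination of operators $\mathcal M_j$ as in (c), with coefficients independent of $j$. Choose $q\le\min(2,\sqrt r)$ with $q'\approx\log(2+n)$. By duality and (c),
\[
\Big\|\sum_j\mathcal M_jF_j\Big\|_{L^r}\le n^{1/q'}\Big\|\sum_j(\mathcal M_jF_j)^q\Big\|_{L^{r/q}}^{1/q}\lesssim\log(2+n)\Big\|\sum_jF_j\Big\|_{L^r}.
\]

For the square function part, duality and $P_s^j\lesssim\mathcal M$ allow us to remove $P_s^j$. Let $L_{j,k}$ be the dyadic intervals about the frequency corresponding to $\sigma_j$. On $L_{j,k}$, the symbol $w^\pm_{\sigma_j}$ has sup norm and variation $O(c_{j,k}(s))$, where $c_{j,k}(s)=\min(t,1/t)$ and $t$ is $\ell$ times the length of $L_{j,k}$ in the parameter $\tau$. Since $\sum_kc_{j,k}(s)\lesssim1$,
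\[
|w^\pm_{\sigma_j}f_j|^2\lesssim\sum_kc_{j,k}(s)^{-1}|w^\pm_{\sigma_j}1_{L_{j,k}}(D)f_j|^2 .
\]
Also $\int c_{j,k}(s)\,ds/s\lesssim1$. So (a) and (b) bound this part by $C\|(f_j)\|_{p_1}^2$, and \eqref{E:N} follows.
\end{proof}

Call a symbol \textit{elementary} if it has the form $c\,1_I(\xi)1_J(\eta)\,m$, where $|c|\le1$, $I$ and $J$ are intervals, and $m$ is $1$ or $m_\gamma$ for an admissible $\gamma$. Call a symbol \textit{tame} if it is an integral of elementary symbols against a measure of mass $O(1)$.

By Lemma~\ref{L:chord}, (a) and Minkowski's inequality, \eqref{E:sum} holds for any $n$ tame symbols. Indicator functions of half-planes are tame. Tameness is preserved under multiplication by a function of $\xi$, or of $\eta$, with sup norm and variation $O(1)$. Proposition~\ref{P:sum} is thus a consequence of the next lemma.

\begin{lemma}\label{L:tame}
For admissible $\gamma$, the symbol $\sgn(\eta-\gamma(\xi))$ is tame.
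\end{lemma}

\begin{proof}
We may assume that $\gamma$ is normalized. Let $\mu(X,Y)=XY(1+X^2+Y^2)^{-3/2}$ and $k(\tau)=1+\nu((-\infty,\tau))$. Then
\[
m_\gamma=\mu(\Delta\kappa/\Delta\tau)\big(1_{\tau>\tau'}k(\tau')-1_{\tau<\tau'}k(\tau)\big).
\]
We claim that the two symbols
\begin{equation}\label{E:corner}
1_{\pm\Delta\tau>0}\big(\mu(\kappa'(\tau))-\mu(\Delta\kappa/\Delta\tau)\big)
\end{equation}
are tame. Granting this, $m_\gamma$ differs by a tame symbol from
\[
\mu(\kappa'(\tau))\Big(k(\tau)\sgn\Delta\tau-\int b_\sigma(\tau)(1-b_\sigma(\tau'))\,d\nu(\sigma)\Big).
\]
The integral is tame, and $1/(\mu(\kappa')k)$ is bounded with bounded variation. So $\sgn\Delta\tau$ is tame.

To prove the claim, let $\sigma$ lie between $\tau'$ and $\tau$, and put
\[
t=\frac{\sigma-\tau'}{\tau-\tau'},\qquad\bar\kappa_\sigma(\tau)=\frac{\kappa(\tau)-\kappa(\sigma)}{\tau-\sigma},\qquad U(\sigma)=(1-t)\bar\kappa_\sigma(\tau)+t\kappa'(\sigma).
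\]
Then $U(\tau')=\Delta\kappa/\Delta\tau$, $U(\tau)=\kappa'(\tau)$ and $U'=t\kappa''$. The difference in \eqref{E:corner} therefore equals
\[
\int_{\tau'}^\tau t\,\nabla\mu(U(\sigma))\cdot\kappa''(\sigma)\,d\sigma .
\]
Since $\int|\kappa''|\lesssim1$, it suffices to treat $t\nabla\mu(U(\sigma))$ for fixed $\sigma$. This symbol is restricted to a quadrant with corner $(\alpha(\sigma),-\beta(\sigma))$. There it is a smooth function, uniformly in $\sigma$, of
\[
t_0=\frac{|\eta+\beta(\sigma)|}{|\xi-\alpha(\sigma)|+|\eta+\beta(\sigma)|}\in[0,1],\qquad\bar\kappa_\sigma(\tau),\qquad\bar\kappa_\sigma(\tau').
\]
The last two arguments stay near $(1,1)$. They have variation $O(1)$, being averages of dilates of $\kappa'$. Expanding in a Fourier series in these arguments, we reduce to symbols $\Phi(t_0)$ on the quadrant, with $\|\Phi\|_{C^1}\lesssim1$. Finally,
\[
\Phi(t_0)=\Phi(0)+\int_0^1\Phi'(u)\,1_{t_0>u}\,du,
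\]
and on the quadrant each set $\{t_0>u\}$ agrees with a half-plane.
\end{proof}

\section{Proofs of Propositions~\ref{P:blowup} and~\ref{P:counter}: a counterexample}\label{S:counter}

The first proof follows Meyer's lemma in \cite{Fball}.

\begin{proof}[Proof of Proposition~\ref{P:blowup}]
Let $\zeta_j=(\xi_j,\eta_j)$ be boundary points with unique supporting lines of slopes $-\theta_j$. Put
\[
f_j^R=e^{iR(\xi_jx-\eta_jy)}f_j,\qquad g_j^R=e^{-iR(\xi_jx-\eta_jy)}g_j .
\]
For independent random signs $\epsilon_j$,
\[
\mathbb E\,T_{1_{RE}}\Big(\sum_j\epsilon_jf_j^R,\sum_j\epsilon_jg_j^R\Big)=\sum_jT_{1_{R(E-\zeta_j)}}(f_j,g_j).
\]
By dilation invariance and Khinchin's inequality, the $L^p$ norm of the left side is at most $C\|T_{1_E}\|\,\|(f_j)\|_{p_1}\|(g_j)\|_{p_2}$. As $R\to\infty$, the symbols on the right converge almost everywhere to $\frac12(1\pm\sgn(\theta_j\xi+\eta))$. The signs can be absorbed into $f_j$, and $\sum f_jg_j$ is bounded by H\"older's inequality. Thus $C(-\Theta(E))\lesssim\|T_{1_E}\|+1$.

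The same limit at one interior point of $E$ produces the pointwise product. Hence $\|T_{1_E}\|\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:counter}]
All $H_\theta$ have the same nonzero norm, so $C(\Theta)\gtrsim1$. It therefore suffices to show that $C(\Theta)\gtrsim\log N$ when $N$ is large and $n(\Theta)\ge N^2$. In that case there are $\theta_1,\dots,\theta_N\in\Theta$ with $|\theta_{j+1}|\ge2^N|\theta_j|$. Define the phases
\[
\phi_j(x,y)=|\theta_j|^{1/2}(x/\theta_j+y).
\]
As $j$ increases by one, the $y$-frequency of $\phi_j$ grows and its $x$-frequency shrinks, each by a factor of at least $2^{N/2}$. So a trigonometric polynomial of degree at most $2^{N/4}$ in each $\phi_j$ has the same mean over $\R^2$ as if the $\phi_j$ were independent and uniformly distributed modulo $2\pi$.

Let $u(\phi)=N^{-1}\sum_{k=0}^{N-1}e^{2ik\phi}$, and let $\psi$ be the Fej\'er mean of order $N^2$ of $\sgn\sin\phi$:
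\[
\psi(\phi)=\sum_{m\text{ odd},\ |m|<N^2}\Big(1-\frac{|m|}{N^2}\Big)\frac2{\pi im}\,e^{im\phi}.
\]
Then $|u|\le1$ and $|\psi|\le1$. Writing $\langle\cdot\rangle$ for the mean, we have $\langle|u|^2\rangle=1/N$ and, for large $N$, $\langle\psi^2\rangle\ge1-1/N$. Set
\[
f_j=u(\phi_j)\prod_{i>j}\psi(\phi_i),\qquad g_j=e^{i\phi_j}\overline{u(\phi_j)}\prod_{i<j}\psi(\phi_i),\qquad h=\prod_{i=1}^N\psi(\phi_i).
\]
Both $\sum|f_j|^2$ and $\sum|g_j|^2$ are at most $\sum_j|u(\phi_j)|^2$. For each fixed integer $m$ and large $N$, the $m$th moment of this sum equals that of a sum of $N$ independent variables in $[0,1]$ with mean $1/N$. Hence it is $O_m(1)$.

Let $\xi$ be an $x$-frequency of $f_j$ and $\eta$ a $y$-frequency of $g_j$. Denote by $k$ and $k'$ the corresponding multiples of $\phi_j$, so that $k$ is even and $k'$ is odd. The factors with $i>j$ vary slowly in $x$, and those with $i<j$ vary slowly in $y$. Consequently,
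\[
\theta_j\xi+\eta=|\theta_j|^{1/2}\big(k+k'+O(N^22^{-N/2})\big).
\]
This is nonzero and has the sign of $k+k'$. Applying the symbol of $H_{\theta_j}$ term by term, we obtain exactly
\[
H_{\theta_j}(f_j,g_j)=i\pi\,v(\phi_j)\prod_{i\ne j}\psi(\phi_i),\qquad
v(\phi)=\sum_{|k|<N}\sgn(2k+1)\frac{N-|k|}{N^2}\,e^{i(2k+1)\phi}.
\]
All terms of $\langle\psi v\rangle$ have the same argument, so
\[
|\langle\psi v\rangle|=\frac2\pi\sum_{|k|<N}\frac{N-|k|}{N^2}\Big(1-\frac{|2k+1|}{N^2}\Big)\frac1{|2k+1|}\gtrsim\frac{\log N}N .
\]
It follows that
\begin{equation}\label{E:log}
\Big|\Big\langle h\sum_jH_{\theta_j}(f_j,g_j)\Big\rangle\Big|=\pi N\,|\langle\psi v\rangle|\,\langle\psi^2\rangle^{N-1}\gtrsim\log N .
\end{equation}

To pass to Schwartz functions, let $\Phi_R=\Phi(\cdot/R)$, where $\Phi\ge0$ is a nonzero Schwartz function with compact Fourier support. The symbol is constant near each frequency pair above. So for large $R$,
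\[
H_{\theta_j}(\Phi_Rf_j,\Phi_Rg_j)=\Phi_R^2H_{\theta_j}(f_j,g_j).
\]
By the moment bounds, for large $R$ we also have
\[
\|(\Phi_Rf_j)\|_{p_1}\|(\Phi_Rg_j)\|_{p_2}\|\Phi_Rh\|_{L^{p'}}\lesssim R^2 .
\]
Pair \eqref{E:vector} with $\Phi_Rh$, divide by $R^2$, and let $R\to\infty$. By \eqref{E:log}, we get $C(\Theta)\gtrsim\log N$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CHL} J. Chen, M. Hsu and F. Y.-H. Lin, \emph{A sharp H\"ormander condition for bilinear Fourier multipliers with Lipschitz singularities}, arXiv:2403.04721.
\bibitem{Ci} V. Ciccone, \emph{A note on bilinear multipliers with convex singularities}, arXiv:2505.04517.
\bibitem{CMS} R. Coifman, Y. Meyer and E. M. Stein, \emph{Some new function spaces and their applications to harmonic analysis}, J. Funct. Anal. 62 (1985).
\bibitem{CF} A. C\'ordoba and R. Fefferman, \emph{On the equivalence between the boundedness of certain classes of maximal and multiplier operators in Fourier analysis}, Proc. Nat. Acad. Sci. USA 74 (1977).
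\bibitem{DG} C. Demeter and S. Z. Gautam, \emph{Bilinear Fourier restriction theorems}, arXiv:1201.2724.
\bibitem{DKT} P. Durcik, V. Kova\v c and C. Thiele, \emph{Power-type cancellation for the simplex Hilbert transform}, J. Anal. Math. 139 (2019).
\bibitem{DR} P. Durcik and J. Roos, \emph{Averages of simplex Hilbert transforms}, Proc. Amer. Math. Soc. 149 (2021).
\bibitem{Fball} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971).
\bibitem{Fdouble} C. Fefferman, \emph{On the divergence of multiple Fourier series}, Bull. Amer. Math. Soc. 77 (1971).
\bibitem{FS} C. Fefferman and E. M. Stein, \emph{Some maximal inequalities}, Amer. J. Math. 93 (1971).
\bibitem{Gautam} S. Z. Gautam, \emph{On curvature and the bilinear multiplier problem}, arXiv:0907.4216.
\bibitem{Grafakos} L. Grafakos, \emph{Classical Fourier Analysis}, 3rd ed., Springer, 2014.
\bibitem{GL} L. Grafakos and X. Li, \emph{The disc as a bilinear multiplier}, Amer. J. Math. 128 (2006).
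\bibitem{Kovac} V. Kova\v c, \emph{Boundedness of the twisted paraproduct}, Rev. Mat. Iberoam. 28 (2012).
\bibitem{KTZ} V. Kova\v c, C. Thiele and P. Zorin-Kranich, \emph{Dyadic triangular Hilbert transform of two general functions and one not too general function}, Forum Math. Sigma 3 (2015).
\bibitem{LS} F. Y.-H. Lin and L. Slav\'ikov\'a, \emph{Rough averages of triangular Hilbert transforms}, arXiv:2607.20206.
\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. USA 75 (1978).
\bibitem{OAI} OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point}, preprint, 2026, \url{github.com/openai/math}.
\bibitem{RdF} J. L. Rubio de Francia, \emph{A Littlewood--Paley inequality for arbitrary intervals}, Rev. Mat. Iberoam. 1 (1985).
\bibitem{ST} O. Saari and C. Thiele, \emph{Paraproducts for bilinear multipliers associated with convex sets}, arXiv:2102.10305.
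\bibitem{Z} P. Zorin-Kranich, \emph{Cancellation for the simplex Hilbert transform}, Math. Res. Lett. 24 (2017).
\end{thebibliography}

\end{document}
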